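\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\Conf}{\mathrm{Conf}_N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\W}{\mathcal W}
\newcommand{\step}[2]{\smallskip\noindent{\bf step #1} #2.}

\title{On the prescription of multiple chemotactic aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A solution of the planar parabolic-elliptic Keller-Segel equation which blows up leaves finitely many Dirac masses, each a multiple of $8\pi$. We prove the converse: the points, the multiples, the blow up time and any larger total mass can all be prescribed. We also show that every nondegenerate equilibrium of $N$ logarithmic charges in a quadratic well is the pattern of a collision of $N$ aggregates. No symmetry is used.
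\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper deals with the Patlak-Keller-Segel equation in the plane:
\begin{equation}\label{pks}
\pa_tu=\nabla\cdot(\nabla u+u\nabla\phi_u),\qquad
\nabla\phi_u=\frac1{2\pi}\frac{x}{|x|^2}\star u,\qquad u_{|t=0}=u_0\geq0 .
\end{equation}
The mass $M=\int u$ is conserved, and is unchanged by the scaling $u\mapsto\la^2u(\la^2t,\la x)$. Blow up occurs exactly when $M$ exceeds the mass $8\pi$ of the steady state $Q=8(1+|x|^2)^{-2}$, see \cite{BDP}, \cite{Wei}.

We use the following Cauchy theory, see \cite{Wei} and the full statement in \cite{BC}. Each nonnegative $u_0\in L^1$ generates a unique maximal mild solution $u\in\mathcal C([0,T),L^1)$. It is nonnegative, classical for $t>0$, and continuous from $(0,T)$ to $W^{k,1}\cap W^{k,\infty}$ for all $k$. If $T<\infty$, then $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$. If $u_0^n\to u_0$ in $L^1$ and $T'<T$, then for large $n$ the solutions $u_n$ exist on $[0,T']$, and they converge to $u$ in $\mathcal C([0,T'],L^1)$.

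When $T<\infty$, the solution has a trace at the blow up time, and this trace is {\it quantized}:
\begin{equation}\label{trace}
u(t)\,dx\rightharpoonup\mu_T=\sum_{i=1}^k8\pi n_i\,\delta_{a_i}+f\,dx,\qquad n_i\in\{1,2,\dots\},\quad f\in L^1 .
\end{equation}
The $a_i$ are the blow up points, and $n_i$ is the number of aggregates of mass $8\pi$ which meet at $a_i$. The formula \eqref{trace} tells which singularities are allowed. The question we address is which of them occur.

\subsection{Previous results}

The formation of finitely many Dirac masses was proved on bounded domains by Senba and Suzuki \cite{SS}. Quantization is due to Suzuki \cite{Su1}, \cite{Su2}. Chen, Li and Wang \cite{CLW} developed a general blow up analysis, in which the aggregates that meet at one point are governed, in the variable $y=(x-a_i)/\sqrt{T-t}$, by the renormalized energy
\begin{equation}\label{defW}
\W(y)=\frac14\sum_{j=1}^N|y_j|^2-4\sum_{j<k}\log|y_j-y_k|,\qquad N=n_i .
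\end{equation}

Far less is known on the existence side. A single aggregate was constructed by Herrero and Vel\'azquez \cite{HV}. Rapha\"el and Schweyer \cite{RS} proved that this regime is stable among radial solutions, and Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN1} removed the symmetry. It is the only radial regime by a theorem of Mizoguchi \cite{Miz}. Buseghin, D\'avila, del Pino and Musso \cite{BDPM} obtained blow up at $k$ given points, with all $n_i=1$ and a mass slightly above $8\pi k$.

Seki, Sugiyama and Vel\'azquez \cite{SSV} predicted by formal asymptotics that several peaks may coalesce at one point, with mass $8\pi N$. The rigorous result closest to ours is that of Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN2}. They construct a solution, even in both variables, with $k=1$ and $n_1=2$, and they determine its profile and speed. To our knowledge, no solution of \eqref{pks} was known with some $n_i\geq3$, nor with a collision at one point and a second blow up point elsewhere. See \cite{BC} for a recent review.

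\subsection{Connection with other blow up problems}

For the semilinear heat equation, Merle \cite{Me} prescribed the blow up points by combining a degree argument with the continuity of the blow up time. We follow this general plan. Two features are different here. The continuity of the blow up time is a critical question, because the concentrated mass sits exactly at the threshold $8\pi$. Moreover the aggregates move, merge and exchange mass, so that they cannot be labelled along the flow. Singularities made of several interacting solitons are known for a few other equations, see \cite{CZ} for a wave equation and \cite{MaR} for the mass critical Schr\"odinger equation. These constructions, like \cite{CGMN2}, start from an accurate approximate solution. We shall not need one.

\subsection{Statement of the results}

Our first result is that \eqref{trace} and the conservation of mass are the only constraints on the singular part.

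\begin{theorem}[Prescribed aggregation]\label{thm1}
Let $T,M>0$, let $a_1,\dots,a_k$ be $k\geq1$ distinct points of $\R^2$, let $n_1,\dots,n_k$ be positive integers, and let $N=\sum n_i$. There exists a solution of \eqref{pks} of mass $M$ which blows up at time $T$ with a trace of the form
$$\mu_T=\sum_{i=1}^k8\pi n_i\,\delta_{a_i}+f\,dx,\qquad f\in L^1,$$
if and only if $M>8\pi N$. In this case one may take $u_0\in\mathcal C^\infty_c(\R^2)$.
\end{theorem}

The geometry of a collision can be prescribed as well. Identify $\R^2$ with $\C$, and let $\Conf\subset\C^N$ be the set of $N$-tuples of distinct points. The energy $\W$ is invariant by rotation. We call a critical point $y^*\in\Conf$ {\it nondegenerate} if the kernel of $\nabla^2\W(y^*)$ is the line $\R\,iy^*$.

\begin{theorem}[Prescribed collision]\label{thm2}
Let $N\geq2$, let $y^*$ be a nondegenerate critical point of $\W$, and let $M>8\pi N$. There exists a nonnegative $u_0\in\mathcal C_c^\infty(\R^2)$ of mass $M$ whose solution satisfies:\\
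{\em (i) Blow up}: $T=1$, and $\mu_T=8\pi N\delta_0+f\,dx$ with $f\in L^1$.\\
{\em (ii) Pattern of the collision}: for some real function $\alpha(t)$,
$$(1-t)\,u\big(t,\sqrt{1-t}\,e^{i\alpha(t)}y\big)\,dy\to8\pi\sum_{j=1}^N\delta_{y_j^*}\quad\mbox{vaguely as } t\to1.$$
\end{theorem}

{\it Comments on the results}

\smallskip
{\it 1. Examples.} For every $N\geq2$, the zeroes of the $N$-th Hermite polynomial, multiplied by $\sqrt8$, form a nondegenerate critical point. So does the regular $N$-gon of radius $2\sqrt{N-1}$ when $N\neq7$, see Appendix \ref{appB}. Any number of aggregates can therefore collide along a line. For $N=2$ we recover the positions $\pm2\sqrt{T-t}$ of \cite{CGMN2}. Theorem \ref{thm2} puts no restriction on the Morse index or on the symmetries of $y^*$. Conversely, Proposition \ref{proplimit} shows that (ii) can only hold at a critical point.

\smallskip
{\it 2. On the data.} In both theorems, $u_0$ is a sum of $N$ translated and dilated copies of one bump function, plus a fixed flat background. Only $3N$ parameters are adjusted.

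\smallskip
{\it 3. What is not proved.} Our description stops at the parabolic scale. In contrast with \cite{CGMN2}, we do not determine the inner profile or the speed of concentration of each aggregate. We do not show that $\alpha(t)$ converges, and degenerate critical points are left open.

\smallskip
{\bf Notations.} $B_r(a)$ is the open disc, $B_r=B_r(0)$, and $E^\rho$ is the open $\rho$-neighborhood of a set $E$. We fix a smooth radial function $0\leq\chi\leq1$ which equals $1$ on $B_1$, is positive on $B_2$ and vanishes elsewhere. We write $\mu_t=u(t)dx$ for $t<T$. Vague convergence is tested on $\mathcal C_c$, and narrow convergence on bounded continuous functions. For $z\in\C^N$, with repetitions allowed, we set
$$[z]=8\pi\sum_{j=1}^N\delta_{z_j}.$$
Constants may depend on an upper bound $M$ for the mass.

\subsection{Strategy of the proof}

{\it Step 1: The flux}. The starting point is an idea of \cite{RS}. The functions $1$ and $|y|^2$ belong to the generalized kernel of the adjoint of the linearized operator at $Q$. Rapha\"el and Schweyer localize them far outside the soliton core, and pair them with the equation. The core then drops out, and the blow up law is decided by a flux term. We apply this computation to the nonlinear equation itself. Our test function $h$ equals $1-|x|^2/2$ near the origin, and is continued by an exponential tail which gives a sign to the flux. It is centered by an orthogonality condition. The outcome is that $\int hu-8\pi$, once positive, grows exponentially. An aggregate of mass $8\pi$ is thus pushed above the threshold by any amount of surrounding mass. We deduce that $T$ and $\mu_T$ depend continuously on $u_0$ at {\it every} blow up solution.

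\smallskip
{\it Step 2: A parity argument}. We ask that $N$ bumps produce $N$ aggregates at time $1$ at given distinct points. This is a system of $3N$ continuous equations in $3N$ unknowns, invariant under permutations of the bumps. When the target points are far apart, the number of its solutions up to permutation is odd, in the sense of degree theory. This parity survives when the targets move, because two bumps coincide only in codimension three. The solutions stay in a compact set as the targets merge, and Theorem \ref{thm1} follows.

\smallskip
{\it Step 3: Shooting backwards}. At small scales and backwards in time, the aggregates follow the gradient flow of $\W$ up to small errors. We let the targets depend on the solution in such a way that the unstable modes at $y^*$ are cancelled. The same parity argument provides a fixed point, and Theorem \ref{thm2} follows.

\smallskip
Section \ref{secconc} gathers the concentration estimates. Section \ref{secflux} contains the flux inequality and the continuity of the blow up time. The parity argument occupies section \ref{sectop}, and the two theorems are proved in section \ref{secproof}.

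\section{Concentration estimates}\label{secconc}

The results of this section are essentially known, see \cite{SS}, \cite{Su1}, \cite{Su2}, \cite{CLW}. We need them for sequences of solutions with no moment assumption, so we include short proofs.

\subsection{Local masses}

For $\psi\in W^{2,\infty}(\R^2)$, the usual symmetrization gives
\begin{equation}\label{weak}
\frac d{dt}\int\psi u=\int u\Delta\psi-\frac1{4\pi}\iint H_\psi(x,y)u(x)u(y)\,dxdy,
\end{equation}
where $H_\psi(x,y)=(\nabla\psi(x)-\nabla\psi(y))\cdot(x-y)/|x-y|^2$. Hence
\begin{equation}\label{lip}
\Big|\int\psi\,d\mu_t-\int\psi\,d\mu_{t'}\Big|\leq C\|\nabla^2\psi\|_{L^\infty}|t-t'| .
\end{equation}
Taking for $\psi$ a mollification of the indicator of $E^{\rho/2}$, we obtain for all Borel sets $E$ and all $\rho>0$:
\begin{equation}\label{transport}
\mu_t(E)\leq\mu_{t'}(E^\rho)+C_M\frac{|t-t'|}{\rho^2}.
\end{equation}
If $T<\infty$, it follows that $(\mu_t)_{t<T}$ is tight and has a narrow limit $\mu_T$. The bounds \eqref{lip}, \eqref{transport} then hold on $[0,T]$.

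We also use the linear theory of
\begin{equation}\label{linear}
\pa_tw=\nabla\cdot(\nabla w+bw),\qquad b\in L^\infty_{\rm loc}.
\end{equation}
Nonnegative weak solutions obey interior H\"older estimates and the Harnack inequality \cite{AS}. In particular the strong maximum principle holds: if $O$ is open and connected, and a nonnegative solution on $(t_0,t_1]\times O$ vanishes at a point of $\{t_1\}\times O$, then it vanishes identically. For \eqref{pks}, the drift is controlled by
\begin{equation}\label{drift}
|\nabla\phi_u(x)|\leq r\|u\|_{L^\infty(B_r(x))}+\frac M{2\pi r}.
\end{equation}

\begin{lemma}[Regularity below $8\pi$]\label{lemreg}
Let $\eta>0$, $[t_0-r^2,t_0]\subset(0,T)$, and assume that $\mu_t(B_{2r}(x_0))\leq8\pi-\eta$ on this interval. Then $u(t_0,\cdot)\leq C(M,\eta)r^{-2}$ on $B_r(x_0)$.
\end{lemma}

\begin{proof}
\step{1}{An ancient solution} Normalize $r=1$, $(t_0,x_0)=(0,0)$, and let $u_n$ be a sequence which violates the claim. Let $d(t,x)=\min(2-|x|,\sqrt{1+t})$, and let $(t_n,x_n)$ maximize $d^2u_n$ on $[-1,0]\times\overline{B_2}$. Denote the maximum by $\Lambda_n^2\to\infty$, and set $\la_n^{-2}=u_n(t_n,x_n)$. The solutions $U_n(s,y)=\la_n^2u_n(t_n+\la_n^2s,x_n+\la_ny)$ satisfy $U_n(0,0)=1$, and $U_n\leq4$ on $[-\Lambda_n^2/2,0]\times B_{\Lambda_n/2}$. By \eqref{drift} and the H\"older estimates, a subsequence converges locally uniformly on $(-\infty,0]\times\R^2$ to some $U$. The mass outside $B_R$ contributes $O(M/R)$ to the field on compact sets, so $\nabla\phi_{U_n}\to\nabla\phi_U$ locally uniformly. Thus $U$ is a bounded weak solution of \eqref{pks}, with $U(0,0)=1$ and $\int U(s)\leq8\pi-\eta$.

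\step{2}{Rigidity} We use a monotonicity argument from \cite{Wei}, see also \cite{FT}. Let $\tau=1-s$, $k(X)=e^{-|X|^2/8\tau}$, and
$$J(s)=\iint k(x-y)U(s,x)U(s,y)\,dxdy .$$
Since $\nabla\phi_U$ and $\|U(s)\|_{L^1}$ are bounded, we may test the equation of $U(s,x)U(s,y)$ against $k(x-y)$. We have $\pa_sk+2\Delta k=-k/\tau$. With $X_1=x-y$, $X_2=y-z$, $X_3=z-x$, we obtain after a cyclic symmetrization
$$J'=-\Big(1-\frac{\int U}{8\pi}\Big)\frac J\tau-\frac1{24\pi\tau}\iiint\Big(\sum_ik(X_i)X_i\Big)\cdot\Big(\sum_i\frac{X_i}{|X_i|^2}\Big)U(x)U(y)U(z).$$
The integrand is nonnegative. Indeed, assume $|X_1|\leq|X_2|\leq|X_3|$. As $\sum X_i=0$, both vectors have the form $pX_1-qX_3$ with $p,q\geq0$, and $2X_1\cdot X_3=|X_2|^2-|X_1|^2-|X_3|^2\leq0$. Therefore $J'\leq-\eta J/(8\pi\tau)$, and $J(0)\leq M^2(1-s)^{-\eta/8\pi}$ for all $s<0$. So $J(0)=0$, which contradicts $U(0,0)=1$.
\end{proof}

\begin{lemma}[Blow up above $8\pi$]\label{lemsuper}
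For $\eta>0$ there is $K=K(M,\eta)$ such that, if $\mu_t(B_r(a))\geq8\pi+\eta$, then $T-t\leq Kr^2$.
\end{lemma}

\begin{proof}
Otherwise, after scaling, there are solutions $u_n$ with $T_n\to\infty$ and $\int_{B_1}u_n(0)\geq8\pi+\eta$. A subsequence of $u_n(0)$ converges vaguely to a measure of total mass $m\geq8\pi+\eta$. If $\la_n\to\infty$ slowly enough, then $v_n(t,x)=\la_n^2u_n(\la_n^2t,\la_nx)$ is defined on $[0,1]$, and $v_n(0)\to m\delta_0$ vaguely.

Let $R$ be large, $\rho=\sqrt R$ and $\psi=|x|^2\chi(x/R)$, so that $|\nabla^2\psi|\leq C$. By \eqref{transport}, for large $n$ and all $t\in[0,1]$, the masses of $v_n(t)$ in $B_\rho$ and in $B_{2R}$ are both $m+O(\rho^{-2})$. We have $\Delta\psi=4$ on $B_\rho$ and $H_\psi=2$ on $B_\rho\times B_\rho$. Moreover $H_\psi=O(\rho/R)$ on $B_\rho\times B_{2R}^c$, and $H_\psi=0$ on $B_{2R}^c\times B_{2R}^c$. Hence \eqref{weak} gives
$$\frac d{dt}\int\psi v_n\leq4m-\frac{m^2}{2\pi}+C\Big(\frac1{\rho^2}+\frac\rho R\Big).$$
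Fix $R$ so that the right hand side is negative. Since $\int\psi v_n(0)\to0$, we get $\int\psi v_n(1)<0$ for large $n$, which is absurd.
\end{proof}

\subsection{Limits of solutions}

In the statements below, a solution on $[t_0,t_1]$ is allowed to blow up at $t_1$. Its value at $t_1$ is then its trace.

\begin{lemma}[Compactness]\label{lemcomp}
Let $u_n$ be solutions on $[t_0,t_1]$ of mass at most $M$. Along a subsequence, $\mu^n_{t_n}\to\mu_t$ vaguely whenever $t_n\to t$. The family $(\mu_t)$ is tight and has constant mass. The set
$$\Omega=\{(t,x)\in(t_0,t_1]\times\R^2:\ \mu_t(\{x\})<8\pi\}$$
is relatively open. On $\Omega$, the $u_n$ converge locally uniformly to a continuous solution $w$ of an equation of the form \eqref{linear}.
\end{lemma}

\begin{proof}
The convergence follows from \eqref{lip} and Ascoli's theorem. The limit satisfies \eqref{lip} for $\psi=\chi(\cdot/R)$, which gives constant mass and tightness. If $(t,x)\in\Omega$, choose $\rho,\eta>0$ with $\mu_t(\overline{B_{2\rho}(x)})<8\pi-2\eta$. By \eqref{transport}, $\mu^n_{t'}(B_\rho(x))\leq8\pi-\eta$ for $t'$ near $t$ and large $n$. Lemma \ref{lemreg} and \eqref{drift} then bound $u_n$ and $\nabla\phi_{u_n}$ in a relative neighborhood of $(t,x)$. We conclude from the H\"older estimates, taking for $b$ a weak-$*$ limit of $\nabla\phi_{u_n}$.
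\end{proof}

\begin{proposition}[Point dynamics]\label{proplimit}
Let $u_n$ be solutions on $[-s_n,0]$ of mass at most $M$, with $s_n\to\infty$. Assume that $\mu_0^n$ converges vaguely to a nonzero measure $\mu_0$ with finite support. Then $\mu_0(\R^2)=8\pi N$ for some integer $N$. Along a subsequence, the limit given by Lemma \ref{lemcomp} is $\mu_s=[y(s)]$ for all $s<0$, where $y(s)\in\Conf$ solves
\begin{equation}\label{ode}
\dot y_j=-4\sum_{k\neq j}\frac{y_j-y_k}{|y_j-y_k|^2}.
\end{equation}
\end{proposition}

\begin{proof}
\step{1}{No diffuse part} Fix $s_0<0$. Lemma \ref{lemsuper} shows that no atom of $\mu_{s_0}$ has mass larger than $8\pi$. Let $S$ be the finite set of its atoms of mass $8\pi$, so that the slice of $\Omega$ at time $s_0$ is $\R^2\setminus S$. By tightness, there is $R$ such that $\mu_0$ is supported in $B_R$ and $(s_0-1,0]\times\{|x|>R\}\subset\Omega$. On this set $w$ vanishes at time $0$, hence everywhere by the strong maximum principle.

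Any $x\notin S$ lies in a bounded connected open set $O$ which meets $\{|x|>R\}$ and whose closure avoids $S$. For small $\delta>0$ we have $(s_0-\delta,s_0]\times O\subset\Omega$, and the maximum principle gives $w(s_0,x)=0$. Thus $\mu_{s_0}=8\pi\sum_{a\in S}\delta_a$. The number $N$ of atoms is constant since the mass is.

\step{2}{Motion of the atoms} By the vague continuity of $\mu_s$, the atoms can be labelled continuously. Let $v\in\R^2$, and let $\psi\in\mathcal C_c^\infty$ equal $v\cdot x$ near $y_j(s_0)$ and vanish near the other atoms. We integrate \eqref{weak} for $u_n$ over a short interval around $s_0$, and let $n\to\infty$. The function $\Delta\psi$ vanishes near the atoms, and $H_\psi$ vanishes when both points are near the same atom. Also $H_\psi(x,y)\to0$ as $|y|\to\infty$, uniformly in $x$. Only the interactions between $y_j$ and the other atoms remain:
$$8\pi\,v\cdot\dot y_j=-\frac{2(8\pi)^2}{4\pi}\sum_{k\neq j}\frac{v\cdot(y_j-y_k)}{|y_j-y_k|^2}.$$
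This is \eqref{ode}.
\end{proof}

If $y$ solves \eqref{ode} and $\delta\in\R$, then
\begin{equation}\label{gradflow}
Y(\sigma)=e^{-\sigma/2}y(\delta-e^\sigma)\quad\mbox{solves}\quad Y'=-\nabla\W(Y).
\end{equation}

\begin{proposition}[Structure of the trace]\label{proptrace}
If $T<\infty$, then \eqref{trace} holds with $k\geq1$. The function $f$ is continuous and positive away from the $a_i$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lemcomp} to the constant sequence. Let $S$ be the finite set of atoms of $\mu_T$ of mass at least $8\pi$. Away from $S$, $u$ extends continuously to $t=T$. The strong maximum principle shows first that $u>0$ for $0<t<T$, and then that $f>0$ away from $S$. By tightness and Lemma \ref{lemreg}, $u$ is bounded near $t=T$ outside a large disc. Since $u$ is unbounded, $S$ is not empty. Finally, for $a\in S$, apply Proposition \ref{proplimit} to $\la_n^2u(T+\la_n^2s,a+\la_nx)$ with $\la_n\to0$. The traces converge to $\mu_T(\{a\})\delta_0$, so $\mu_T(\{a\})$ is a multiple of $8\pi$.
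\end{proof}

\section{The flux inequality}\label{secflux}

Lemmas \ref{lemreg} and \ref{lemsuper} say nothing when the concentrated mass equals $8\pi$. We now treat this borderline case. Localized moments were used to prove blow up in \cite{BCKZ} and, for radial solutions, in \cite{BZ}. Here we need an inequality with no symmetry and no loss at the threshold.

\subsection{The test function}

Let
$$h(x)=\begin{cases}1-\frac12|x|^2&\mbox{for } |x|\leq1,\\[2pt] \frac12e^{2-2|x|}&\mbox{for } |x|\geq1.\end{cases}$$
Then $h\in W^{2,\infty}$, and $\nabla h=-q\,x$ with $q=1$ for $|x|\leq1$ and $q=2h/|x|$ for $|x|\geq1$. We have $0<q\leq\min(1,2h)$, $|\nabla h|\leq2h$ and $|\nabla^2h|\leq Ch$. Treating separately $|x-y|\leq1$ and $|x-y|\geq1$, we deduce
\begin{equation}\label{Hbound}
|H_h(x,y)|\leq C\,\frac{h(x)+h(y)}{1+|x-y|}.
\end{equation}
The quantity $\Delta h+4q$ describes diffusion in the field of a point mass $8\pi$. It equals $2h+|x|^2$ for $|x|<1$, and $(4+6/|x|)h$ for $|x|>1$. Therefore
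\begin{equation}\label{tail}
\Delta h+4q\geq\tfrac94h\qquad\mbox{for } |x|\geq\tfrac12 .
\end{equation}

\begin{lemma}[Flux inequality]\label{lemflux}
There exist $\eta_0,L_0,C_0>0$, depending only on $M$, with the following property. Let $L\geq L_0$, and let $u\geq0$ have mass at most $M$ and satisfy
$$\int u\nabla h=0,\qquad\int hu\geq8\pi,\qquad\int_{B_{2L}}u\leq8\pi+\eta_0 .$$
Then
$$\int u\Delta h-\frac1{4\pi}\iint H_h(x,y)u(x)u(y)\geq2\Big(\int hu-8\pi\Big)-C_0e^{-2L}.$$
\end{lemma}

\begin{proof}
\step{1}{Core and exterior} Let $D=B_{1/2}$ and $v=u\mathbf 1_{D^c}$. Set
$$m=\int_Du,\qquad I=\int_D|x|^2u,\qquad G=\int hv,\qquad\beta=\eta_0+\frac1L,$$
so that $\int hu=m-I/2+G$. The assumptions give $\int_{B_{2L}}(1-h)u\leq\eta_0+CMe^{-4L}$, and $1-h\geq\frac18$ outside $D$. Hence $\int_{B_{2L}}v\leq C\beta$. It follows that $G\leq C\beta$, that $|m-8\pi|\leq C\beta$, and that
\begin{equation}\label{theta}
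\vartheta(x):=\int\frac{v(y)\,dy}{1+|x-y|}\leq C\beta\qquad\mbox{for } |x|\leq L .
\end{equation}
The orthogonality condition controls the first moment of the core:
\begin{equation}\label{moment}
\Big|\int_Dxu\Big|=\Big|\int v\nabla h\Big|\leq2G .
\end{equation}

\step{2}{The three interactions} In the core, $\Delta h=-2$ and $H_h=-1$. Its own contribution is thus exactly
$$-2m+\frac{m^2}{4\pi}=2(m-8\pi)+\frac{(m-8\pi)^2}{4\pi}\geq2(m-8\pi).$$
For $x\in D$ and $y\notin D$, we have
$$-H_h(x,y)=q(y)+(1-q(y))\frac{x\cdot(x-y)}{|x-y|^2}.$$
The last term vanishes unless $|y|>1$, in which case
$$\frac{x\cdot(x-y)}{|x-y|^2}=-\frac{x\cdot y}{|y|^2}+O\Big(\frac{|x|^2}{|y|^2}\Big).$$
By \eqref{moment} and \eqref{theta}, the interaction between the core and the exterior satisfies
$$-\frac1{2\pi}\iint_{D\times D^c}H_h\,u\,u\geq\frac m{2\pi}\int qv-C(G+I)\vartheta(0)\geq4\int qv-C\beta(G+I).$$
Finally, by \eqref{Hbound}, \eqref{theta} and the bound $\vartheta\leq M$ for $|x|\geq L$,
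$$\Big|\iint H_h\,v\,v\Big|\leq C\int h\vartheta v\leq C\beta G+Ce^{-2L}.$$

\step{3}{Conclusion} We add these bounds to $\int v\Delta h$ and use \eqref{tail}. The left hand side of the claimed inequality is at least
\begin{multline*}
2(m-8\pi)+\tfrac94G-C\beta(G+I)-Ce^{-2L}\\
=2\Big(\int hu-8\pi\Big)+I+\tfrac14G-C\beta(G+I)-Ce^{-2L}.
\end{multline*}
It suffices to choose $\eta_0$ and $L_0$ so that $C\beta\leq\frac14$.
\end{proof}

\subsection{Continuity of the blow up time}

\begin{proposition}[Continuity]\label{propcont}
Let $u_0^n\to u_0$ in $L^1$, and assume that $T<\infty$. Then $T_n\to T$. Moreover, if $t_n\leq T_n$ and $t_n\to t\leq T$, then $\mu^n_{t_n}\to\mu_t$ narrowly.
\end{proposition}

\begin{proof}
Let $M$ bound all the masses. The Cauchy theory gives $\liminf T_n\geq T$, and $u_n(t')\to u(t')$ in $L^1$ for $t'<T$. The last claim follows by comparing, through \eqref{lip}, the times $t_n$ and $t$ with a fixed $t'<T$ close to $t$.

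Assume now that $T_n\geq T+2\delta$ along a subsequence, with $\delta>0$. Then $\mu_T^n\to\mu_T$ narrowly. By Lemma \ref{lemsuper}, there is $r>0$ such that
\begin{equation}\label{apriori}
\mu_t^n(B_{2r}(a))\leq8\pi+\eta_0\qquad\mbox{for all } a\in\R^2,\ t\leq T+\delta .
\end{equation}
Let $a_1$ be a blow up point of $u$. By Proposition \ref{proptrace}, $c_0=\int_{B_{r/2}(a_1)}f>0$. Choose $R>0$ so small that $L=r/R$ satisfies
$$L\geq\max(L_0,2),\qquad C_0e^{-2L}\leq c_0e^{-L},\qquad c_0\exp\Big(\frac\delta{R^2}-\frac rR\Big)>M .$$
Define the Lipschitz function
$$Z_n(t)=\max_{a\in\R^2}\int h\Big(\frac{x-a}R\Big)u_n(t,x)\,dx-8\pi .$$
On $B_{r/2}(a_1)$ we have $h((x-a_1)/R)\geq2e^{-L}$. Since $\mu_T(\{a_1\})\geq8\pi$, we obtain $Z_n(T)\geq c_0e^{-L}$ for large $n$.

Let $t\in(T,T+\delta)$ be a point of differentiability of $Z_n$ with $Z_n(t)\geq0$, and let $a$ be a maximizer at this time. Then $Z_n'(t)$ is the time derivative of the integral with $a$ frozen. By maximality and \eqref{apriori}, the function $R^2u_n(t,a+R\,\cdot)$ satisfies the assumptions of Lemma \ref{lemflux}. With \eqref{weak}, this gives
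$$R^2Z_n'(t)\geq2Z_n(t)-c_0e^{-L}.$$
Hence $Z_n$ stays above $c_0e^{-L}$, and $R^2Z_n'\geq Z_n$ almost everywhere on $[T,T+\delta]$. We get $Z_n(T+\delta)\geq c_0e^{-L}e^{\delta/R^2}>M$, which is impossible.
\end{proof}

\section{The topological argument}\label{sectop}

In this section $N\geq1$ and $M>8\pi N$ are fixed. We construct solutions which blow up at time $1$ at $N$ given distinct points, with bounds that do not deteriorate when these points approach each other.

\subsection{Description of the family of data}

Fix $m$ with $8\pi<m\leq8\pi+1/N$ and $Nm\leq M$. Fix also $\Theta\in\mathcal C_c^\infty(B_1)$, nonnegative with integral $1$. Let $P=\R^2\times(0,\infty)$. For $\theta=(x_j,\e_j)_{1\leq j\leq N}\in P^N$, set
\begin{equation}\label{data}
u_0^\theta(x)=\sum_{j=1}^N\frac m{\e_j^2}\,\Theta\Big(\frac{x-x_j}{\e_j}\Big)+\omega(x).
\end{equation}
The background $\omega$ is specified below. We choose, in this order:
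\begin{itemize}
\item $\rho_0\geq1$ with $2C_M/\rho_0^2\leq\frac14$, where $C_M$ is the constant of \eqref{transport};
\item $K_0=K(M,m-8\pi)$ from Lemma \ref{lemsuper}, and $K_1\geq2$ with $C_MK_0/(K_1-1)^2<m-8\pi$;
\item $\e_-\in(0,1)$ with $K_0\e_-^2+24\pi NK_1\e_-<1$;
\item $\e_+>1$ such that a bump with $\e_j\geq\e_+$ puts mass at most $\frac1{4N}$ in any disc of radius $\rho_0+1$;
\item $\ell=2K_1\e_++\rho_0+1$, $r_0=10\ell$, and $z^0\in\Conf$ with mutual distances at least $4r_0$;
\item a radius $R$, as large as we wish, with $z^0\in B_R^N$;
\item a nonnegative $\omega\in\mathcal C_c^\infty$ of mass $M-Nm$, so flat that it puts mass at most $\frac14$ in any union of $N+1$ discs of radius $R+3r_0$.
\end{itemize}
The map $\theta\mapsto u_0^\theta$ is continuous with values in $L^1$, and is invariant under permutations of the $N$ factors of $P^N$. Let $T(\theta)$ and $\mu^\theta_t$ refer to the corresponding solution. By Lemma \ref{lemsuper} and \eqref{transport}, for each $j$,
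\begin{equation}\label{bump}
T(\theta)\leq K_0\e_j^2,\qquad\mu_t^\theta(B_{K_1\e_j}(x_j))>8\pi\quad\mbox{for } t\leq T(\theta).
\end{equation}
We set
$$t^\theta=\min(T(\theta),2),\qquad\mu^\theta=\mu^\theta_{t^\theta}.$$
Both depend continuously on $\theta$ by Proposition \ref{propcont}. The measure $\mu^\theta$ charges every nonempty open set. From \eqref{transport},
\begin{equation}\label{spread}
\mu^\theta(E)\leq\int_{E^{\rho_0}}u_0^\theta+\frac14 .
\end{equation}
In particular, there is only room for $N$ aggregates:
\begin{equation}\label{budget}
\mu^\theta(E)\leq8\pi N+2\quad\mbox{if $E$ is covered by $N+1$ discs of radius $2r_0$.}
\end{equation}
For $z\in\C^N$, with repetitions allowed, let
$$\Sigma(z)=\{\theta\in P^N:\ T(\theta)=1,\ \ \mu^\theta\geq[z]\}.$$

\begin{lemma}[A priori bounds]\label{lemsigma}
If $\theta\in\Sigma(z)$, then the singular part of $\mu^\theta$ is exactly $[z]$. The set $\{(\theta,z):\ z\in\overline{B_R}^{\,N},\ \theta\in\Sigma(z)\}$ is compact.
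\end{lemma}

\begin{proof}
By Proposition \ref{proptrace}, a larger singular part would put mass $8\pi(N+1)$ on at most $N+1$ points, against \eqref{budget}. The set in question is closed by the continuity of $T(\theta)$ and $\mu^\theta$. On this set, $\e_j>\e_-$ by \eqref{bump}. By \eqref{spread}, $u_0^\theta$ has mass at least $8\pi N-\frac14$ in $B_{R+\rho_0}$. Any $N-1$ bumps, together with $\omega$, contribute at most $8\pi(N-1)+\frac54$. So each bump has mass at least $1$ in $B_{R+\rho_0}$. This bounds $\e_j$ from above, and then $|x_j|$.
\end{proof}

\subsection{Setting up the equations}

For $z\in\Conf$, let $r=\min(r_0,\frac14\min_{i\neq j}|z_i-z_j|)$. The discs $B_{2r}(z_j)$ are disjoint. Consider the measures
$$\nu_j=\chi\Big(\frac{x-z_j}r\Big)\mu^\theta ,$$
and let $p_j\in\R^2$ be the point whose two coordinates are the medians of the two marginals of $\nu_j$. These medians are unique, since $\nu_j$ is carried by $B_{2r}(z_j)$ and charges all its nonempty open subsets. A limit of medians is a median of the narrow limit, so $p_j$ is continuous in $(\theta,z)$. If a set carries more than half of the mass of $\nu_j$, then $p_j$ lies in every closed rectangle with sides parallel to the axes which contains this set. Next, let
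$$s_j=\frac{Nr_0}r\int_0^r\big(8\pi-\mu^\theta(B_\rho(p_j))\big)_+\,d\rho\geq0 .$$
It is continuous in $(\theta,z)$ by dominated convergence, since a finite measure charges at most countably many concentric circles. It vanishes if and only if $\mu^\theta(\{p_j\})\geq8\pi$. We define
$$F(\theta,z)=\big(p_j-z_j,\ t^\theta+s_j-1\big)_{1\leq j\leq N}\in\R^{3N}.$$
This map is continuous. It depends on $\theta$ only through $u_0^\theta$, so it is invariant under permutations of the bumps.

\begin{lemma}[Zeroes of $F$]\label{lemzero}
If $F(\theta,z)=0$, then $\theta\in\Sigma(z)$.
\end{lemma}

\begin{proof}
We have $t^\theta\leq1$, so $t^\theta=T(\theta)$. Moreover $p_j=z_j$ and $s_j=1-T(\theta)\leq1$ for all $j$. The integrand defining $s_j$ is nonincreasing, hence $\mu^\theta(B_r(z_j))\geq8\pi-1/N$. Let $a$ be a blow up point. By \eqref{budget}, it must lie in one of these discs, say $B_r(z_i)$. By \eqref{budget} again,
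$$\nu_i(\R^2)\leq8\pi N+2-(N-1)(8\pi-1/N)<16\pi .$$
So the atom $a$ carries more than half of $\nu_i$. Thus $p_i=a$ and $s_i=0$. It follows that $T(\theta)=1$, and then that all the $s_j$ vanish.
\end{proof}

\begin{lemma}[Distant targets]\label{lemstart}
Let $V=\{\theta:\ |x_j-z_j^0|_\infty<\ell,\ \e_-<\e_j<\e_+\mbox{ for all } j\}$. The $N!$ permuted copies of $\overline V$ are disjoint. Every zero of $F(\cdot,z^0)$ lies in a permuted copy of $V$, and the Brouwer degree $\deg(F(\cdot,z^0),V,0)$ equals $1$.
\end{lemma}

\begin{proof}
The first claim is clear. Note that $r=r_0$ here.

\step{1}{Location of the zeroes} A zero belongs to $\Sigma(z^0)$. By \eqref{spread}, $u_0^\theta$ then has mass at least $8\pi-\frac14$ in each disc $B_{\rho_0}(z_j^0)$. The background and the bumps with $\e_i\geq\e_+$ contribute at most $\frac12$. So some bump with $\e_i<\e_+$ meets this disc, and $|x_i-z_j^0|<\ell$. Distinct $j$ give distinct $i$, and $\e_i>\e_-$ by \eqref{bump}. Hence a permutation of $\theta$ lies in $V$.

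\step{2}{Signs on the faces} Let $\theta\in\overline V$. Only the $j$-th bump meets $B_{2r_0+\rho_0+1}(z_j^0)$, so \eqref{spread} gives $\nu_j(\R^2)\leq m+\frac12<16\pi$. The disc $B_{K_1\e_j}(x_j)$ is contained in $B_{r_0}(z_j^0)$, and by \eqref{bump} it carries more than half of $\nu_j$. Therefore
$$|p_j-x_j|_\infty\leq K_1\e_j\leq\ell/2 .$$
On a face where a coordinate of $x_j-z_j^0$ equals $\pm\ell$, the same coordinate of $p_j-z_j^0$ has the sign $\pm$.

If $\e_j=\e_-$, then $\mu^\theta(B_\rho(p_j))\geq8\pi$ for $\rho\geq3K_1\e_-$. Hence
$$t^\theta+s_j\leq K_0\e_-^2+24\pi NK_1\e_-<1 .$$
If $\e_j=\e_+$, then \eqref{spread} gives $\mu^\theta(B_1(p_j))\leq1$, so that $s_j\geq8\pi-1>1$.

On each face of the box $V$, the corresponding component of $F(\cdot,z^0)$ thus has the outward sign. The linear homotopy to $\theta-\theta_c$, where $\theta_c$ is the center of $V$, does not vanish on $\pa V$, and the degree is $1$.
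\end{proof}

\subsection{A fixed point theorem}

We allow the targets to depend on an auxiliary parameter, which itself depends on the solution. This will be needed for Theorem \ref{thm2}.

\begin{proposition}[Fixed point]\label{propfix}
Let $\mathcal K\subset\R^d$ be nonempty, compact and convex, with $d\geq0$. Let $z:\mathcal K\to\Conf\cap B_R^N$ and $\mathcal G:P^N\times\mathcal K\to\mathcal K$ be continuous, and assume that $\mathcal G$ is invariant under permutations of the factors of $P^N$. Then there exists $(\theta,\kappa)$ with
$$\theta\in\Sigma(z(\kappa)),\qquad\mathcal G(\theta,\kappa)=\kappa .$$
In particular, $\Sigma(z)\neq\emptyset$ for every $z\in\Conf\cap B_R^N$.
\end{proposition}

\begin{proof}
Fix $\kappa_0\in\mathcal K$, and let $\Pi:\R^d\to\mathcal K$ be the nearest point projection. Let $(z^\tau)_{0\leq\tau\leq1}$ be a path from $z^0$ to $z(\kappa_0)$ in the connected open set $\Conf\cap B_R^N$. On $P^N\times\R^d$, we run the homotopy $(F(\theta,z^\tau),\kappa-\kappa_0)$, followed by
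$$\Big(F\big(\theta,z((1-\tau)\kappa_0+\tau\Pi\kappa)\big),\ \ \kappa-(1-\tau)\kappa_0-\tau\,\mathcal G(\theta,\Pi\kappa)\Big),\qquad0\leq\tau\leq1 .$$
All these maps are invariant under permutations. At a zero we have $\kappa\in\mathcal K$, so the zero set of the whole homotopy is compact by Lemmas \ref{lemzero} and \ref{lemsigma}. By Lemma \ref{lemstart}, the initial map satisfies the assumptions of Lemma \ref{lemparity}, on the product of $V$ and a ball centered at $\kappa_0$. The final map therefore has a zero, and we conclude with Lemma \ref{lemzero}.
\end{proof}

\section{Construction of the singularities}\label{secproof}

\subsection{Prescribing the Dirac masses}

\begin{proof}[Proof of Theorem \ref{thm1}]
The condition $M>8\pi N$ is necessary, because $\mu_T$ has mass $M$ and $f>0$ by Proposition \ref{proptrace}. Conversely, let $M>8\pi N$. By scaling we may assume $T=1$. Let $z\in\C^N$ list the points $a_i$, each repeated $n_i$ times, and take $R>\max|a_i|$ in section \ref{sectop}. Choose $z^l\in\Conf\cap B_R^N$ with $z^l\to z$. Proposition \ref{propfix} gives $\theta_l\in\Sigma(z^l)$. By Lemma \ref{lemsigma}, a subsequence converges to some $\theta\in\Sigma(z)$, and the datum $u_0^\theta$ has the required properties.
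\end{proof}

\subsection{Prescribing the collision}

\begin{proof}[Proof of Theorem \ref{thm2}]
We use the family \eqref{data}. Let $\dist$ be a metric for the vague topology on nonnegative measures of mass at most $M$.

\step{1}{Coordinates near the critical orbit} Let $\mathcal O=\{e^{i\alpha}y^*:\alpha\in\R\}$, and let $\Phi$ be the time one map of $Y'=-\nabla\W(Y)$. It is smooth near $\mathcal O$ and commutes with rotations. Let $\mathcal V$ be the orthogonal complement of $iy^*$ in $\R^{2N}$, and let $A$ be the restriction of $\exp(-\nabla^2\W(y^*))$ to $\mathcal V$. By nondegeneracy, there are an $A$-invariant splitting $\mathcal V=\mathcal V^-\oplus\mathcal V^+$ and $\gamma\in(0,1)$ such that $A$ on $\mathcal V^-$ and $A^{-1}$ on $\mathcal V^+$ have norm at most $\gamma$. Set $\|\xi\|=\max(|\xi^-|,|\xi^+|)$.

The map $(\alpha,\xi)\mapsto e^{i\alpha}(y^*+\xi)$ is a local diffeomorphism from $\R\times\mathcal V$ to $\C^N$ near $(0,0)$. Hence, for small $\xi\in\mathcal V$ and $\zeta\in\C^N$,
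\begin{equation}\label{normal}
\Phi(y^*+\xi)+\zeta=e^{i\beta}(y^*+A\xi+g),\qquad|\beta|\leq1,\quad\|g\|\leq C(\|\xi\|^2+|\zeta|),
\end{equation}
where $\beta\in\R$ and $g\in\mathcal V$ are smooth functions of $(\xi,\zeta)$. We fix $\rho>0$ small, depending only on $y^*$. In particular, $\|g\|\leq(1-\gamma)\rho$ whenever $\|\xi\|\leq\rho$ and $|\zeta|\leq\rho^2$. Define the tube
$$\mathcal T=\{e^{i\alpha}(y^*+\xi):\ \alpha\in\R,\ \|\xi\|\leq\rho\}.$$
By compactness, there is $\e'>0$ with the following property. If $y\in\mathcal T$, $p\in\C^N$ and $\dist([p],[y])\leq\e'$, then after relabelling $p$,
\begin{equation}\label{label}
|p-y|\leq\rho^2,\qquad|\Phi(p)-\Phi(y)|\leq\rho^2/2 .
\end{equation}
To read off positions from a measure $\nu$, let $d_0=\frac1{10}\min_{i\neq j}|y_i^*-y_j^*|$ and
$$c(\nu,y)=\Big(\frac1{8\pi}\int(x-y_j)\,\chi\Big(\frac{x-y_j}{d_0}\Big)d\nu(x)\Big)_{1\leq j\leq N}.$$
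This is continuous in $(\nu,y)$. Moreover $c([p],y)=p-y$ when $y$ is near $\mathcal O$ and $|p-y|\leq d_0$.

\step{2}{From one scale to the next} For integers $1\leq k\leq n$, let
$$\la_k=e^{-k/2},\qquad t_{k,n}=1+e^{-n}-e^{-k},\qquad\nu_{k,n}^\theta(E)=\mu^\theta_{\min(t_{k,n},T(\theta))}(\la_kE).$$
Note that $t_{n,n}=1$. By Proposition \ref{propcont}, $\nu_{k,n}^\theta$ is continuous in $\theta$. We claim that there is $k_0$ such that, for all $n\geq k>k_0$, $\hat y\in\mathcal T$ and $\theta\in\Sigma(\la_n\hat y)$:
\begin{itemize}
\item[(a)] $\dist(\nu^\theta_{n,n},[\hat y])\leq\e'$;
\item[(b)] if $y\in\mathcal T$ and $\dist(\nu^\theta_{k,n},[y])\leq\e'$, then $\zeta=c(\nu^\theta_{k-1,n},\Phi(y))$ satisfies $|\zeta|\leq\rho^2$ and $\dist(\nu^\theta_{k-1,n},[\Phi(y)+\zeta])\leq\e'$.
\end{itemize}
Indeed, consider a sequence of counterexamples with $k\to\infty$, where $k=n$ in case (a). By Lemma \ref{lemsigma}, we may assume that $\theta\to\theta_\infty\in\Sigma(0,\dots,0)$, $\hat y\to\hat y_\infty$, $y\to y_\infty$ and $e^{k-n}\to\delta\in[0,1]$. Consider the rescaled solutions $\la_k^2u^\theta(1+\la_k^2s,\la_kx)$. Their traces at $s=0$ dominate $[e^{(k-n)/2}\hat y]$. On the other hand, for every $r>0$,
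$$\limsup\mu^\theta(\overline{B_r})\leq\mu^{\theta_\infty}(\overline{B_r}),$$
and the right hand side tends to $8\pi N$ as $r\to0$. The traces therefore converge vaguely to $[\sqrt\delta\,\hat y_\infty]$. This rules out (a).

For (b), the times $t_{k,n}$ and $t_{k-1,n}$ correspond in the limit to $s=\delta-1$ and $s=\delta-e$. By Proposition \ref{proplimit}, along a subsequence, $\nu^\theta_{k,n}\to[p]$ for some $p\in\Conf$; when $\delta=1$, this holds with $p=\hat y_\infty$, and the solution of \eqref{ode} is continuous up to $s=0$. We have $\dist([p],[y_\infty])\leq\e'$, and we label $p$ according to \eqref{label}. By \eqref{gradflow}, $\nu^\theta_{k-1,n}\to[\Phi(p)]$. Hence $\zeta\to\Phi(p)-\Phi(y_\infty)$, which has norm at most $\rho^2/2$, and $\dist(\nu^\theta_{k-1,n},[\Phi(y)+\zeta])\to0$. This contradiction proves the claim.

\step{3}{Shooting} Fix $n>k_0$ so large that $\la_n\mathcal T\subset B_R^N$. Let $\mathcal K$ be the compact convex set of sequences
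$$\kappa=(\alpha_k,\xi_k)_{k_0\leq k\leq n},\qquad|\alpha_k|\leq n-k,\qquad\xi_k\in\mathcal V,\quad\|\xi_k\|\leq\rho .$$
Write $y^k=e^{i\alpha_k}(y^*+\xi_k)\in\mathcal T$, and set $z(\kappa)=\la_ny^n$. For $\theta\in P^N$ and $k_0<k\leq n$, let $\zeta_k$ be the projection of $c(\nu^\theta_{k-1,n},\Phi(y^k))$ onto the closed ball of radius $\rho^2$. By \eqref{normal},
$$\Phi(y^k)+\zeta_k=e^{i(\alpha_k+\beta_k)}(y^*+A\xi_k+g_k),\qquad|\beta_k|\leq1,\quad\|g_k\|\leq(1-\gamma)\rho,$$
with $\beta_k$ and $g_k$ continuous in $(\theta,\kappa)$. We define $\mathcal G(\theta,\kappa)=(\tilde\alpha_k,\tilde\xi_k)_k$ by $\tilde\alpha_n=0$, $\tilde\xi_n^-=0$, $\tilde\xi_{k_0}^+=0$, and for $k_0<k\leq n$:
$$\tilde\alpha_{k-1}=\alpha_k+\beta_k,\qquad\tilde\xi^-_{k-1}=A\xi_k^-+g_k^-,\qquad\tilde\xi_k^+=A^{-1}(\xi_{k-1}^+-g_k^+).$$
Since $\gamma(2-\gamma)\leq1$, this map takes its values in $\mathcal K$. It is continuous and invariant under permutations of the bumps. Proposition \ref{propfix} gives $\theta_n$ and $\kappa$ such that
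$$\theta_n\in\Sigma(\la_ny^n),\qquad y^{k-1}=\Phi(y^k)+\zeta_k\quad\mbox{for } k_0<k\leq n .$$
We now argue by descending induction on $k$, starting from (a). At each stage, (b) shows that the projection in the definition of $\zeta_k$ is inactive, and that the bound passes from $k$ to $k-1$. Thus
$$\dist(\nu^{\theta_n}_{k,n},[y^k])\leq\e'\qquad\mbox{for } k_0\leq k\leq n .$$

\step{4}{Passing to the limit} By Lemma \ref{lemsigma}, a subsequence of $\theta_n$ converges to some $\theta\in\Sigma(0,\dots,0)$. The solution $u=u^\theta$ satisfies (i). Let $\nu_k(E)=\mu^\theta_{1-e^{-k}}(\la_kE)$. By Proposition \ref{propcont} and the compactness of $\mathcal T$,
\begin{equation}\label{trapped}
\min_{y\in\mathcal T}\dist(\nu_k,[y])\leq\e'\qquad\mbox{for all } k\geq k_0 .
\end{equation}
Let $t_l\to1$, and let $k_l$ be the integer part of $-\log(1-t_l)$. We apply Proposition \ref{proplimit} to $\la_{k_l}^2u(1+\la_{k_l}^2s,\la_{k_l}x)$. By \eqref{gradflow}, the limit at time $s=-e^\sigma$ is $[e^{\sigma/2}Y(\sigma)]$, where $Y$ solves $Y'=-\nabla\W(Y)$ on the whole line. For integer $\sigma$, we have $[Y(\sigma)]=\lim\nu_{k_l-\sigma}$. By \eqref{trapped} and \eqref{label}, $Y(\sigma)$ is then within $C\rho$ of the union of the relabelled copies of $\mathcal O$. The same follows for all real $\sigma$, with a larger $C$ depending only on $y^*$.

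This union consists of finitely many disjoint circles. Since $\rho$ is small, $Y$ stays near one of them, which we may assume is $\mathcal O$. Write $Y(\sigma)=e^{i\alpha(\sigma)}(y^*+\xi(\sigma))$, and let $S=\sup_\sigma\|\xi(\sigma)\|\leq C\rho$. By \eqref{normal}, $\xi(\sigma+1)=A\xi(\sigma)+O(S^2)$. Reading this forward on $\mathcal V^-$ and backward on $\mathcal V^+$, we get $S\leq\gamma S+CS^2$. Hence $S=0$, and $Y$ is a constant point of $\mathcal O$.

The times $t_l$ correspond to values of $s$ in $[-1,-1/e]$. So along a subsequence, $(1-t_l)u(t_l,\sqrt{1-t_l}\,y)dy$ converges to $[e^{i\alpha}y^*]$ for some $\alpha$. The sequence $t_l$ was arbitrary, and (ii) follows.
\end{proof}

\appendix

\section{A parity lemma}\label{appA}

The following is the usual homotopy invariance of the degree modulo $2$, see \cite{Mil}, carried out on the quotient by permutations. The group acts on $X=P^N\times\R^d$ by permuting the factors of $P^N$. We set $D=3N+d$.

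\begin{lemma}\label{lemparity}
Let $H:[0,1]\times X\to\R^D$ be continuous and invariant under permutations, with compact zero set. Let $V$ be a relatively compact open subset of $X$ such that the $N!$ permuted copies of $\overline V$ are disjoint. Assume that the zeroes of $H(0,\cdot)$ lie in the union $V'$ of the copies of $V$, and that $\deg(H(0,\cdot),V,0)$ is odd. Then $H(1,\cdot)$ has a zero.
\end{lemma}

\begin{proof}
Assume it has none. Let $U$ be an invariant, relatively compact open subset of $X$ which contains $\overline{V'}$ and the zeroes of all the maps $H(\tau,\cdot)$. For some $c>0$, we have $|H|\geq3c$ on the compact set
$$([0,1]\times\pa U)\ \cup\ (\{1\}\times\overline U)\ \cup\ (\{0\}\times(\overline U\setminus V')).$$
Approximating $H$ by a polynomial map and averaging over the group, we find a smooth invariant $\tilde H$ with $|\tilde H-H|<c$ on $[0,1]\times\overline U$.

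Let $\Delta\subset X$ be the set where two of the factors coincide. It is a finite union of manifolds of dimension $D-3$, so $\tilde H([0,1]\times\Delta)$ has measure zero in $\R^D$. By Sard's theorem, we can choose $v$ outside this set, with $|v|<c$, which is a regular value of both $\tilde H$ and $\tilde H(0,\cdot)$. Then $\tilde H^{-1}(v)\cap([0,1]\times\overline U)$ is a compact one dimensional manifold, with boundary in $\{0\}\times V'$. It avoids $[0,1]\times\Delta$, so the group acts freely on it. The quotient is a compact one dimensional manifold, whose boundary points correspond to the solutions of $\tilde H(0,\cdot)=v$ in $V$. Their number has the parity of $\deg(H(0,\cdot),V,0)$, so it is odd. This is impossible.
\end{proof}

\section{Nondegenerate configurations}\label{appB}

We recall two classical computations, see \cite{Cal}, \cite{Hav}. In complex notation,
$$(\nabla\W(y))_j=\frac{y_j}2-4\sum_{k\neq j}\frac1{\overline{y_j-y_k}},\qquad
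(\nabla^2\W(y)\xi)_j=\frac{\xi_j}2+4\sum_{k\neq j}\frac{\overline{\xi_j-\xi_k}}{(\overline{y_j-y_k})^2}.$$

{\it The line.} The zeroes $x_j$ of the $N$-th Hermite polynomial satisfy $x_j=\sum_{k\neq j}(x_j-x_k)^{-1}$. Hence $y=\sqrt8\,x$ is critical. The Hessian acts as $\frac12(1+\mathcal A)$ on $\R^N$ and as $\frac12(1-\mathcal A)$ on $i\R^N$, where
$$(\mathcal A\xi)_j=\sum_{k\neq j}\frac{\xi_j-\xi_k}{(x_j-x_k)^2}.$$
For $0\leq p\leq N-1$, $\mathcal A$ sends $(x_j^p)_j$ to $p\,(x_j^p)_j$ plus the values of a polynomial of lower degree. Its eigenvalues are thus $0,1,\dots,N-1$, and the kernel of the Hessian has dimension one.

\smallskip
{\it The polygon.} Let $\varpi=e^{2\pi i/N}$. For $0\leq p\leq N-1$, an induction on $p$ gives
$$S_p:=\sum_{k=1}^{N-1}\frac{1-\varpi^{k(p+1)}}{(1-\varpi^k)^2}=\frac{N-1-p(N-p)}2 .$$
The case $p=0$ shows that $y_j=2\sqrt{N-1}\,\varpi^j$ is critical. For $c\in\C$, the Hessian sends $(c\,\varpi^{j(1+p)})_j$ to
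$$\Big(\frac c2\,\varpi^{j(1+p)}+\frac{S_p}{N-1}\,\bar c\,\varpi^{j(1-p)}\Big)_j .$$
Its eigenvalues are therefore $\frac{p(N-p)}{2(N-1)}$ and $1-\frac{p(N-p)}{2(N-1)}$, for $0\leq p\leq N-1$. The first family vanishes only at $p=0$. The second vanishes when $(p-2)(N-p-2)=2$, which happens only for $N=7$.

\end{document}
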